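\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[comma]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\cov}{\mathbf{Cov}}
\newcommand{\vr}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\De}{\mathrm d}
\newcommand{\hh}{\mathfrak h}
\newcommand{\kk}{\mathsf k}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Level lines of the $(\nabla+\Delta)$-model]{Level lines of the $(\nabla+\Delta)$-model converge to SLE$_4$}
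\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the zero level line of the two-dimensional $(\nabla+\Delta)$-model, with suitable opposite boundary values on two arcs, converges to chordal SLE$_4$. The convergence holds in the Hausdorff metric, jointly with the field, and answers a question of Cipriani, Dan and Hazra. The result covers even, uniformly convex gradient interactions of any finite range: the field need not be Gaussian, monotone, or invariant under lattice rotations. The main step is a rigidity theorem in the continuum. It says that a local, sign-symmetric and non-degenerate notion of level set percolation for the Gaussian free field must have the Schramm--Sheffield curve as its zero level line.
\end{abstract}
\maketitle

\section{Introduction}
A random interface on $\Z^2$ is a field of real heights $\vr=(\vr_x)$. Given a Hamiltonian $H$, a finite set $\Lambda$ and a boundary condition $\xi$, its law is
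\begin{equation}\label{eq:Gibbs}
\prob^\xi_\Lambda(\De\vr)\propto\e^{-H(\vr)}\prod_{x\in\Lambda}\De\vr_x\prod_{x\notin\Lambda}\delta_{\xi_x}(\De\vr_x),
\end{equation}
where only the terms of $H$ that involve $\Lambda$ are kept. The $(\nabla+\Delta)$-model describes a membrane that resists both stretching and bending:
\begin{equation}\label{eq:mixed}
H(\vr)=\sum_x\big(V_1(\nabla\vr_x)+V_2(\Delta\vr_x)\big),
\end{equation}
with $\nabla\vr_x=(\vr_{x+e_i}-\vr_x)_{i=1,2}$ and $\Delta\vr_x=\frac14\sum_{y\sim x}(\vr_y-\vr_x)$. For quadratic $V_1$ and $V_2$, \citet{CDH} proved that the scaling limit is the Gaussian free field (GFF). In their fourth open problem they asked whether the zero level line converges to SLE$_4$.

Gaussian scaling limits are known for many interfaces, see for instance \citet{NS,Miller11,Thoma,BCS}. Such a limit concerns averages of the field. A level line depends on the signs of individual heights, and its limit has been identified in far fewer cases. \citet{SS09,SS13} proved convergence to SLE$_4$ for the discrete GFF and showed that the limit is a function of the continuum field. \citet{Miller10} extended the convergence to isotropic, uniformly convex nearest-neighbour potentials. A recent preprint \citep{OAI} treats uniform real Lipschitz functions on the triangular lattice, and \citet{ALS} obtained Hausdorff convergence of an interface of the GFF on the metric graph.

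All the fields in these works on level lines are monotone in their boundary conditions. In the proofs of Schramm--Sheffield and Miller, monotonicity underlies the central step, which shows that the mean height beside the level line is asymptotically constant. Already for quadratic potentials, the model~\eqref{eq:mixed} violates the FKG lattice condition and the maximum principle, because $\Delta^2$ has positive off-diagonal entries.

In this article we answer the question of \citet{CDH} positively, for non-quadratic potentials too, and for general interactions of finite range. We never condition the lattice field on its level line. Instead we show that the crossing events of any scaling limit satisfy a few axioms, and that these axioms determine the level line.

\section{Main results}
\subsection{The model and its generalizations}
Let $\mathcal N\subset\Z^2$ be finite with $0\in\mathcal N$. We consider
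\begin{equation}\label{eq:H}
H(\vr)=\sum_xU\big((\nabla\vr_{x+y})_{y\in\mathcal N}\big)
\end{equation}
under the following assumption.
\begin{enumerate}[label=(U)]
\item The function $U$ is even and $C^2$, its Hessian is bounded, and there is $c>0$ such that $D^2U(\zeta)[v,v]\ge c|v_0|^2$ for all $\zeta,v\in(\R^2)^{\mathcal N}$.
\end{enumerate}
This includes~\eqref{eq:mixed} for even $C^2$ potentials with $c\le D^2V_1\le C$ and $0\le V_2''\le C$. It also includes the Gaussian models of \citet{CDH},
\begin{equation}\label{eq:gauss}
H(\vr)=\tfrac12\Big\langle\vr,\sum_{i=1}^k\kappa_i(-\Delta)^i\vr\Big\rangle,\qquad\kappa_1>0,\quad\kappa_2,\ldots,\kappa_k\ge0.
\end{equation}

\subsection{Convergence of the level line}
Let $D$ be a bounded Jordan domain with smooth boundary, and let $\sx\ne\sy$ split $\partial D$ into arcs $\partial_+$ and $\partial_-$. Put $\Lambda_N=\{x\in\Z^2:\dist(x,(ND)^c)>2\}$. The \emph{two-arc boundary condition of height $b$} equals $b$ at the sites closer to $N\partial_+$ than to $N\partial_-$, and $-b$ at the others.

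Cut every lattice square along the same diagonal, extend $\vr$ affinely to each triangle, and set $\vr^N(z)=\vr(Nz)$. The boundary condition changes sign twice, so the zero set of $\vr^N$ contains an arc $\gamma_N$ which runs through $D$ from $\sx$ to $\sy$, up to errors of order $1/N$. This is the \emph{zero level line}.

We normalize the GFF by the form $(f,g)_\nabla=\int\nabla f\cdot\nabla g$ and fix $\lambda=\sqrt{\pi/8}$. By \citet[Theorems 1.1 and 1.2]{SS13}, a GFF $h$ with boundary values $\pm\lambda$ on two arcs of a simply connected domain determines a chordal SLE$_4$ curve $\eta$, its \emph{level line}. This curve is simple and meets the boundary only at its endpoints. Given $\eta$, the restrictions of $h$ to its two sides are independent GFFs with constant boundary values $\lambda$ and $-\lambda$. The field $-h$ has the same level line, reversed.

\begin{theorem}[Scaling limit of the level line]\label{thm:main}
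Assume \textup{(U)}. There is a symmetric positive definite matrix $\bar a$, depending only on $U$, with the following property. Let $\vr$ have the two-arc boundary condition of height
\[
\lambda_U=\sqrt{\pi/8}\,(\det\bar a)^{-1/4}.
\]
Then $(\vr^N,\gamma_N)$ converges in distribution to $(h,\eta)$, in the product of the $H^{-1}_{\rm loc}(D)$ and Hausdorff topologies. Here $h$ is the GFF with energy $\frac12\int\nabla h\cdot\bar a\nabla h$ and boundary values $\pm\lambda_U$, and $\eta$ is its level line. In particular $\bar a^{-1/2}\eta$ is a chordal \textup{SLE}$_4$ in $\bar a^{-1/2}D$.
\end{theorem}

If $H$ is invariant under quarter turns, then $\bar a$ is scalar and $\eta$ is an SLE$_4$ in $D$. For~\eqref{eq:gauss}, formula~\eqref{eq:abar} below gives $\bar a=\kappa_1I/4$. Thus $\lambda_U=\sqrt{\pi/(2\kappa_1)}$, whatever the bending rigidities are.

\subsection{Rigidity in the continuum}
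Following \citet{SSm}, we describe level sets through crossings of quads. A \emph{quad} $Q$ is an embedding of $[0,1]^2$ in the plane. The images of the two vertical sides are its \emph{ends}, and a \emph{crossing} is a path in $Q$ joining them. We write $Q^*$ for the same set with the other two sides as ends. The \emph{threshold} of a continuous function $F$ is
\[
T_F(Q)=\sup_{\gamma\text{ crossing }Q}\ \min_\gamma F=\inf_{\gamma\text{ crossing }Q^*}\ \max_\gamma F,
\]
where the second equality is planar duality. A quad is \emph{rational} if it is a polygon with rational vertices and corners. It \emph{follows} an arc \emph{within $\eps$} if it lies in the $\eps$-neighbourhood of the arc, and its two ends lie within $\eps$ of the two endpoints.

A \emph{free field} $h$ on a simply connected domain $\Omega\ne\mathbb C$ is the sum of a zero boundary GFF and an independent harmonic function. Let $h$ be coupled with variables $T(Q)\in[-\infty,\infty]$ indexed by the quads in $\Omega$, and write $\kk(h)$ for their conditional law given $h$. We only use countably many quads at a time. We call $T$ a \emph{local model} if the following hold.
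\begin{enumerate}[label=(L\arabic*)]
\item For each finite family of quads, the vector $(T(Q))$ lies a.s.\ in the closure of the set of vectors $(T_F(Q))$ with $F$ continuous.
\item For each $f\in C_c^\infty(\Omega)$ and a.e.\ $h$, one can couple $T\sim\kk(h)$ and $T'\sim\kk(h+f)$ so that $T(Q)+\min_Qf\le T'(Q)\le T(Q)+\max_Qf$.
\item Let $Z\subset O\subset\Omega$ with $Z$ compact and $O$ open. Given $h|_O$, the thresholds of the quads in $Z$ are independent of the pair formed by $h$ and the thresholds of the quads disjoint from $Z$.
\end{enumerate}
The \emph{dual model} $T^*$ is obtained by sampling $\tilde T\sim\kk(-h)$ and setting $T^*(Q)=-\tilde T(Q^*)$. We call $T$ \emph{symmetric} if $T$ and $T^*$ have the same conditional law given $h$.

Let $R_1(z,s),\ldots,R_4(z,s)$ be the four $4s\times s$ rectangles that cover $\{s\le|w-z|_\infty\le2s\}$, with the short sides as ends. Put $T^\circ(z,s)=\min_iT(R_i(z,s))$. Let $h_s(z)$ be the average of $h(z+s\,\cdot)$ against a fixed smooth radial probability density supported in $\{1<|w|<2\}$. Our non-degeneracy condition involves a universal constant $\eps_0>0$, defined in~\eqref{eq:eps0}.
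\begin{enumerate}[label=(R)]
\item There is $M<\infty$ such that for every compact $Z\subset\Omega$,
\[
\limsup_{s\to0}\ \sup_{z\in Z}\prob\big(T^\circ(z,s)<h_s(z)-M\big)\le\eps_0.
\]
\end{enumerate}

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $h$ be a GFF with boundary values $\pm\lambda$ on two arcs of a Jordan domain, and let $\eta$ be its level line. Let $T$ be a symmetric local model over $h$ satisfying \textup{(R)}. Then a.s., for every $\eps>0$, there are rational quads $Q_+$ and $Q_-$ which follow $\eta$ within $\eps$ and satisfy $T(Q_+)>0>T(Q_-^*)$.
\end{theorem}

No invariance of $T$ under translations, rotations or dilations is assumed.

\subsection{Idea of the proofs}
We compare $T$ with a reference model $S$ built from the metric graph GFF. Condition (R) gives $T\ge S-K$ for some large $K$. The main step shows that any $K>0$ can be lowered.

Given $\eta$, the field on its positive side has boundary value $\lambda$. The probability that a negative path of $S$ comes within conformal distance $r$ of a given boundary point is $O(r)$, so a union bound just fails. By symmetry, each scale offers a place where $T$ is not much smaller than $S$. A Cameron--Martin shift routes the negative path through this place, and there it blocks the paths on which $T<-K$. This improves the exponent, in the spirit of the enhancement argument of \citet{AG}. The union bound now succeeds with room to spare, and the room is used to lower $K$.

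On the lattice, (L2) comes from homogenization and (L3) from a localized Helffer--Sj\"ostrand estimate. Condition (R) is deduced from the rigidity argument itself, applied at the scales where it would be worst. A last multiscale argument prevents the level line from creeping along $\partial D$.

\subsection{Outlook and open problems}
\begin{enumerate}[leftmargin=*]
\item Theorem~\ref{thm:main} concerns $\gamma_N$ as a set. For their models, \citet{SS09} and \citet{Miller10} obtain convergence as a curve, which is stronger. We do not prove this here. One would have to exclude that $\gamma_N$ runs back and forth along a piece of $\eta$.
\item Convexity plays no role in Theorem~\ref{thm:rigid}. Can its hypotheses be checked for the non-convex models of \citet{BCS}?
\item If $U$ is not even, is the bulk limit still a level line of the GFF, at a shifted height?
\end{enumerate}

\paragraph{\emph{Structure of the article}} Theorem~\ref{thm:rigid} is proved in Section~\ref{sec:cont} and Theorem~\ref{thm:main} in Section~\ref{sec:lattice}. The two analytic estimates needed on the lattice are derived in Section~\ref{sec:est}.

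\paragraph{\emph{Notation}} Constants $c,C$ may vary between occurrences. We write $\HH$ for the upper half-plane and $\Sigma=\R\times(0,1)$. Rectangles have sides parallel to the axes.

\section{The continuum case}\label{sec:cont}
\subsection{Setup}
We say that $Q$ has an \emph{open crossing at level $\ell$} if $T(Q)\ge\ell$, and a \emph{closed crossing} if $T(Q^*)<\ell$. The level is $0$ unless stated otherwise. By (L1), crossings of finitely many quads can be glued, and open ones avoid closed ones, exactly as for a continuous function. A curve is \emph{open at level $\ell$} if each of its compact subarcs in $\Omega$ is followed, within any $\eps>0$, by a rational quad having an open crossing at level $\ell$. Closed curves are defined likewise.

For two rectangles crossed in the same direction, $R'\succ R$ means that $R'$ extends strictly beyond both ends of $R$, while $R$ extends strictly beyond the other two sides of $R'$. Then $T(R')\le T(R)$.

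Any two free fields have equivalent laws on a relatively compact part of their common domain. By (L3), a local model on $\Omega$ therefore defines a local model over \emph{every} free field on every simply connected subdomain. It can also be pulled back by any conformal embedding into $\Omega$. In (L2) only the values of $f$ near the quads matter. In particular, adding a constant to the field adds the same constant to all thresholds. When several models appear together, they are sampled independently given $h$.

Since $h$ and $h+f$ have equivalent laws, (L2) turns events of positive probability into events of positive probability. We refer to this as \emph{shifting by $f$}. If $T(Q)$ had a finite atom, shifting would produce an atom at every real number. So it has none, and for a fixed quad we need not distinguish strict from weak inequalities.

\begin{lemma}\label{lem:holder}
There is a universal $p\ge1$ with the following property. Let $h$ be a GFF on $\Sigma$ with constant boundary value. Let $E_1,\ldots,E_n$ be events, where $E_k$ depends only on $h$ and on finitely many thresholds of local models in a compact set $Z_k$. Assume one of the following.
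\begin{enumerate}[label=\textup{(\roman*)}]
\item The $Z_k$ lie in distinct integer translates of $[0.1,0.9]\times(0,1)$.
\item Each $Z_k$ is a disc of radius $s_k$ or an annulus with radii $s_k/2$ and $3s_k$. Their $s_k/4$-neighbourhoods are disjoint subsets of $\Sigma$. Each $E_k$ is unchanged when one constant is added to $h$ and to all thresholds.
\end{enumerate}
Then $\prob(\bigcap_kE_k)\le\prod_k\prob(E_k)^{1/p}$.
\end{lemma}
\begin{proof}
Put $g_k=\prob(E_k\mid h)$. By (L3), $\prob(\bigcap E_k)=\E\prod g_k$. Let $\mathcal V_k\subset C_c^\infty(\Sigma)$ consist of the functions that vanish on $Z_k$ in case (i), and that are constant on $Z_k$ in case (ii). By (L2), $g_k$ is a.s.\ invariant under shifts in $\mathcal V_k$. So it is a function of the variables $(h,f)_\nabla$ with $f\perp\mathcal V_k$.

Let $P_k$ be the projection onto $\mathcal V_k^\perp$, and let $\chi_k$ be standard cutoffs with disjoint supports, equal to $1$ on $Z_k$. Then $\|P_kf\|_\nabla\le\|\chi_k(f-c_k)\|_\nabla$, where $c_k=0$ in case (i) and $c_k$ is any constant in case (ii). Poincar\'e's inequality gives $\sum_k\|P_kf\|^2_\nabla\le p\|f\|_\nabla^2$. Equivalently, the joint covariance of the $n$ Gaussian families is at most $p$ times its block diagonal part. Under this condition $\E\prod g_k\le\prod(\E g_k^p)^{1/p}$, by \citet[Theorem 1]{CDP} and finite-dimensional approximation. Finally $g_k^p\le g_k$.
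\end{proof}
The constant in (R) is
\begin{equation}\label{eq:eps0}
\eps_0=\tfrac13\,100^{-3p}.
\end{equation}

\subsection{The metric graph model}
Let $\Omega$ be $\Sigma$ or a rectangle with dyadic corners, with piecewise constant boundary values. Let $\psi_n$ be the GFF on the metric graph of $2^{-n}\Z^2\cap\overline\Omega$. This is the discrete GFF with unit conductances, interpolated by Brownian bridges on the edges. We use three known facts.
\begin{enumerate}[label=(M\arabic*)]
\item Let the boundary values be $u\ge0$. Take a Poisson process of boundary excursions, with intensity $\frac12u(x)u(y)$ times the excursion measure from $x$ to $y$. Add the clusters that it meets in an independent loop soup of intensity $\frac12$. The result has the law of the part of $\{\psi_n>0\}$ connected to the boundary (\citealp{Lupu}; \citealp[Section 2]{ALS}). The excursion measure converges to the Brownian one.
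\item In a rectangle with boundary value $u>0$ on the horizontal sides and $0$ on the vertical ones, $\{\psi_n>0\}$ fails to connect the horizontal sides with probability $\exp(-2u^2\mathcal C_n)$. Here $\mathcal C_n$ is the flux through the bottom side of the discrete harmonic function equal to $1$ on the top side and $0$ on the others \citep{LW}.
\item In a rectangle with boundary values $\pm\lambda$ on two arcs, let $\eta_n$ be the interface bounding the cluster of $\{\psi_n>-\lambda\}$ attached to the positive arc. Then $(\psi_n,\eta_n)\to(h,\eta)$ in law, with the Hausdorff topology for the curves \citep[Proposition 4.7 and Section 5.2]{ALS}.
\end{enumerate}
Define $T_{\psi_n}$ using only paths in the metric graph. Fix a free ultrafilter on $\mathbb N$, and let $(h,S)$ be the limit along it of $(\psi_n,\lambda+T_{\psi_n})$, in law for every finite family of quads.

Let $R_{n,r}=[0,n]\times[r,1-r]$, crossed vertically. For a point $z$ in the interior of a side of $\Omega$ and small $r<\rho<\rho_0$, the \emph{arch} $A(z,r,\rho,\rho_0)$ is the part of $\{\rho\le|w-z|_\infty\le\rho_0\}\cap\Omega$ at distance at least $r$ from that side. Its ends are its two segments at distance $r$.

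\begin{lemma}\label{lem:S}
$S$ is a local model. Its conditional law in a compact set does not depend on $\Omega$ or on the boundary values, and is invariant under integer translations. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $S$ is a.s.\ finite on rectangles. There is $M'$ such that, for $s$ small and locally uniformly in $z$, $\prob(\max_iS(R_i(z,s)^*)>h_s(z)+M')\le\eps_0$.
\item If the boundary values are at least $-\lambda$ everywhere and at least $0$ near $z$, then $\inf_r\prob(S(A(z,r,\rho,\rho_0))>0)\to1$ as $\rho\to0$.
\item On $\Sigma$ with boundary value $b\in[0,\lambda]$ we have $\prob(S(R_{n,r})<0)\le C\e^{-2(b+\lambda)^2n}$, uniformly in $r$.
\item In a dyadic rectangle with boundary values $\pm\lambda$ on two arcs, $\eta$ is a.s.\ closed for $S$ and open for $S^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (L1), extend $\psi_n$ continuously and subtract a large multiple of the distance to the graph. The law of $\psi_n+f$ is a Cameron--Martin tilt of the law of $\psi_n$. In the limit the density is a function of $h$, so it does not alter the conditional law of $S$. This gives (L2).

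Let $Z\subset O$, and let $Z'$ be a compact set disjoint from $Z$. Choose an open dyadic polygonal set $O'$ with $Z\subset O'\Subset O\setminus Z'$. Given the field outside $O'$, the field inside is a zero boundary field plus a harmonic function. Write $h^0+\hh$ for the limit of this decomposition. Near $Z$ we may replace $\hh$ by $\chi\hh$, with a cutoff $\chi\in C_c^\infty(O')$, and this is again a tilt. So, given $h$ and the thresholds in $Z'$, those in $Z$ have law $\kk_{O'}(h^0+\chi\hh)$, where $\kk_{O'}$ refers to the zero boundary field on $O'$. This is a function of $h|_{O'}$ that does not involve $\Omega$, which proves (L3) and the independence of $\Omega$. Translation invariance is inherited from the lattice.

(a) Apply (M1) to $M\pm\psi_n$, with $\psi_n$ of zero boundary values. In the limit, each of $\{\psi_n>-M\}$ and $\{\psi_n<M\}$ crosses a given interior rectangle with probability at least $1-\e^{-cM^2}$, where $c$ depends only on the shapes. This gives finiteness. For the second claim, use the bound in a dyadic square of side comparable to $s$ around $z$. The harmonic part of $h$ in that square, minus $h_s(z)$, is tight on the four rectangles, uniformly in $s$.

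(b) The mass of the Brownian excursions that surround $\{|w-z|_\infty\le\rho\}$ inside $\{|w-z|_\infty<\rho_0\}$ diverges as $\rho\to0$. Apply (M1) to $\psi_n+\lambda$.

(c) In (M1), keep only the excursions and loops contained in $(0,n)\times[0,1]$. They represent the field of (M2) with $u=b+\lambda$. The harmonic function in (M2) differs from $\operatorname{Im}w$ by a term that decays exponentially away from the vertical sides. Hence the limiting flux is at least $n-C$.

(d) A thin rational quad around a subarc of the simple curve $\eta$ is crossed by every path that stays close enough to $\eta$ and joins points close to its endpoints. By (M3) it is eventually crossed by $\eta_n$, so $\eta$ is closed for $S$. Now apply this to $-h$.
\end{proof}

\subsection{Comparison with the metric graph}
\begin{lemma}\label{lem:compare}
Let $T$ be a local model on $\Sigma$ and let $K\in\R$. Suppose that in every dyadic rectangle in $\Sigma$, with boundary values $\pm\lambda$ on two arcs, $\eta$ is a.s.\ open for $T$ at level $-K$. Then $T(R)\ge S(R')-K$ a.s.\ whenever $R'\succ R$.
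\end{lemma}
\begin{proof}
We treat horizontal crossings, the other case being the same. By monotonicity we may take $R=[x_1,x_2]\times[y_1,y_2]$ and $R'=[x_1-2t,x_2+2t]\times[y_1+2t,y_2-2t]$. Work in a dyadic rectangle that contains both in its interior, with boundary value $\lambda$ on the lower half and $-\lambda$ on the upper half. Suppose that the claim fails. After a shift which is constant on $R\cup R'$, we have $T(R)<-K$ and $S(R')>0$ with positive probability.

Consider the two columns over $[x_1-2t,x_1-t]$ and $[x_2+t,x_2+2t]$. By Lemma~\ref{lem:S}(b) we can choose $\rho>0$ so that, still with positive probability, the following also holds. For every $r<\rho$, each column has an $S$-open vertical crossing between the distances $r$ and $\rho$ from the bottom side, and an $S^*$-closed one between the distances $r$ and $\rho$ from the top side.

Now raise the field by a large constant in both columns, from distance $\rho/2$ above the bottom up to height $y_2-2t$. Lower it by a large constant on $[x_1-2t,x_2+2t]\times[y_2-t,y_2-t/2]$, and in both columns from height $y_2-t$ to distance $\rho/2$ below the top. This can be done by a shift $f$ with $f\le0$ on $R$ and on the two upper crossings, and $f\ge0$ on $R'$ and on the two lower ones. Since $S$ and $S^*$ are finite, the following event has positive probability:
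\begin{itemize}
\item $T(R)<-K$;
\item for every $r$, an $S$-open path starts within $r$ of the bottom, climbs one column, crosses $R'$, and descends the other column to within $r$ of the bottom;
\item for every $r$, an $S^*$-closed path hangs from the top in the same way, passing between the heights $y_2-t$ and $y_2-t/2$.
\end{itemize}
The curve $\eta$ keeps a positive distance from the top and bottom sides. By Lemma~\ref{lem:S}(d), it can enter neither the region under the first path nor the region above the second. So, over $(x_1-t,x_2+t)$, it stays between the heights $y_1+2t$ and $y_2-t/2$. It therefore crosses a rectangle $R''\succ R$. Since $\eta$ is open for $T$ at level $-K$, we get $T(R)\ge-K$, a contradiction.
\end{proof}

By Lemma~\ref{lem:S}(d), Lemma~\ref{lem:compare} applies to $S^*$ and gives
\begin{equation}\label{eq:SS}
S^*(R)\ge S(R')\quad\text{a.s.\ whenever }R'\succ R.
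\end{equation}

For the rest of this section we fix a local model that satisfies (R) and the following weakening of symmetry, which is preserved by pull-backs.
\begin{enumerate}[label=(D)]
\item For every quad $Q$, given $h$, the variable $T(Q)$ stochastically dominates $T^*(Q)$.
\end{enumerate}
We consider two statements about its pull-backs by conformal embeddings.
\begin{itemize}[leftmargin=4em]
\item[$\mathsf C(K)$:] Every pull-back to $\Sigma$ satisfies $T(R)\ge S(R')-K$ a.s.\ whenever $R'\succ R$.
\item[$\mathsf W(K)$:] Every pull-back to $\HH$, over the GFF with boundary value $\lambda$, satisfies
\[
\lim_{r\to0}\prob\big(T([x_1,x_2]\times[r,\rho])\ge-K\big)=1\qquad(x_1<x_2,\ \rho>0),
\]
where the rectangle is crossed horizontally.
\end{itemize}

\begin{lemma}\label{lem:WC}
Assume $\mathsf W(K)$. Then for every pull-back, and in every simply connected domain with boundary values $\pm\lambda$ on two arcs, $\eta$ is a.s.\ open at level $-K$. In particular $\mathsf C(K)$ holds.
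\end{lemma}
\begin{proof}
Condition on $\eta$ and let $O$ be its positive side. Then $h|_O$ is a GFF with boundary value $\lambda$. Since $\eta$ is a function of $h$, the rational quads in $O$ still have thresholds with conditional law $\kk(h|_O)$. Apply $\mathsf W(K)$ to the pull-back by a conformal map $\HH\to O$, which extends homeomorphically to the open arc $\eta$. The images of thin rectangles follow any given subarc. Each can be replaced by a nearby rational quad in $O$ that is easier to cross. Lemma~\ref{lem:compare} now gives $\mathsf C(K)$.
\end{proof}

\begin{lemma}\label{lem:start}
$\mathsf C(K_0)$ holds for some $K_0<\infty$.
\end{lemma}
\begin{proof}
Modulo constants, the laws of two free fields on a disc of radius $s$ are at total variation distance $o(1)$ as $s\to0$, locally uniformly in the centre $z$. Indeed, if $\hh$ is harmonic, a cutoff of $\hh-\hh(z)$ at scale $s$ has energy $o(1)$. So (R) holds over every free field.

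Take a pull-back by $g$, over the zero boundary GFF on $\Sigma$. For small $s$, the preimages of the rectangles $R_i(g(z),s|g'(z)|)$ lie in the annulus $\{s/2\le|w-z|\le3s\}$. The corresponding average of the field differs from $h_s(z)$ by $o(1)$ in probability. Call the annulus \emph{good} if these four preimages have $T$-open crossings at level $h_s(z)-M-1$, and $\max_iS(R_i(z,s)^*)\le h_s(z)+M'$. For $s\le s_0$ and $z$ near $R$, it is bad with probability at most $3\eps_0$.

By Lemma~\ref{lem:holder}, the $n$ annuli around $z$ with $s=100^{-k}s_0$, $1\le k\le n$, are all bad with probability at most $100^{-3n}$. A grid of mesh $100^{-n-1}s_0$ has $O(100^{2n})$ points near $R$. So, with probability tending to one, each of them is surrounded by a good annulus.

Suppose that $T(R)<t$ and $S(R')>t+K_0$ for some $t$. The $T$-closed crossing of $R^*$ at level $t$ meets the $S$-open crossing of $R'$ at level $t+K_0$. If $s_0$ is small, both traverse a good annulus around a grid point next to an intersection. This forces $t>h_s(z)-M-1$ and $t+K_0<h_s(z)+M'$, which is impossible for $K_0=M+M'+1$.
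\end{proof}

\subsection{Improving the comparison}
The next lemma is the only place where (D) is used.

\begin{lemma}\label{lem:gap}
Let $K_1>0$. Every disc in $\Sigma$ contains two pairs of rectangles $R\succ\tilde R$, not depending on $T$, with the following property. For every pull-back and every constant boundary value, with probability at least $1/4$ one of the two pairs satisfies
\begin{equation}\label{eq:gap}
T(R)\ge S(\tilde R)-K_1/2.
\end{equation}
\end{lemma}
\begin{proof}
The event is unchanged by adding constants, so we take zero boundary values. Let $(Q_t)_{0<t<1}$ be rectangles in the disc with $Q_{t'}\succ Q_t$ for $t'>t$. The monotone function $t\mapsto\E\arctan S(Q_t)$ has a continuity point $t$. Since $S$ is finite, for small $\tau>0$ we have
\begin{equation}\label{eq:cont}
\prob\big(S(Q_{t-\tau})-S(Q_{t+2\tau})\le K_1\big)\ge1/2.
\end{equation}
Our pairs are $Q_t\succ Q_{t-\tau}$ and $Q_t^*\succ Q_{t+\tau}^*$. Put $\delta=K_1/2$. Using (D), then the equality in law of $h$ and $-h$, and then~\eqref{eq:SS},
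\begin{align*}
\prob\big(T(Q_t^*)\ge S(Q_{t+\tau}^*)-\delta\big)&\ge\prob\big(T^*(Q_t^*)\ge S(Q_{t+\tau}^*)-\delta\big)\\
&=\prob\big(T(Q_t)\le S^*(Q_{t+\tau})+\delta\big)\ge\prob\big(T(Q_t)\le S(Q_{t+2\tau})+\delta\big).
\end{align*}
On the event in~\eqref{eq:cont}, either $T(Q_t)\le S(Q_{t+2\tau})+\delta$ or $T(Q_t)\ge S(Q_{t-\tau})-\delta$. So the probabilities of~\eqref{eq:gap} for the two pairs add up to at least $1/2$.
\end{proof}

\begin{proposition}\label{prop:improve}
For every $K_1>0$ there is $\eps>0$ such that $\mathsf C(K)$ implies $\mathsf W(K-\eps)$ for all $K\ge K_1$.
\end{proposition}
\begin{proof}
Assume $\mathsf C(K)$. Take a pull-back to $\Sigma$, over the GFF with boundary value $b\in[0,\lambda]$, and let $\mathcal A=\{T(R_{n,r})<-K\}$. We shall prove that
\begin{equation}\label{eq:arm}
\prob(\mathcal A)\le C\e^{-(2(b+\lambda)^2+\delta)n}+\e^{-2\pi n},
\end{equation}
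where $C$ and $\delta>0$ depend only on $K_1$. By monotonicity we may assume that $r$ is small. Put $R'=[0.05,n-0.05]\times[r/2,1-r/2]$, crossed vertically. Then $R'\succ R_{n,r}$, so $S(R')<0$ on $\mathcal A$.

\emph{Step 1: good blocks.} Fix $\eps_1>0$ with $2\eps_1^{1/(2p)}\le\e^{-2\pi}$. We call the block $[0,1]\times(0,1)$ \emph{good} if the four conditions below hold, and we translate the definition to the other blocks. The parameters are chosen in turn, so that each condition fails with probability at most $\eps_1/4$. They depend only on $K_1$.

\smallskip
(G1) The six arches $A(z,r/2,\rho,0.02)$, with $z\in\{\frac14,\frac12,\frac34\}\times\{0,1\}$, have $S$-open crossings.
\smallskip

This fixes $\rho$, by Lemma~\ref{lem:S}(b). We take $r<\rho/4$. The \emph{feet} are $[0.45,0.55]\times[r,\rho/2]$ and its mirror image at the top. By (G1) and $\mathsf C(K)$, they have $T$-open vertical crossings at level $-K$. The \emph{bands} are the rectangles $[x-\rho/2,x+\rho/2]\times[\rho/2,1-\rho/2]$ with $x\in\{\frac14,\frac34\}$, crossed vertically.

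\smallskip
(G2) One pair $R\succ\tilde R$ from a fixed finite list in $[0.45,0.55]^2$ satisfies~\eqref{eq:gap}.
\smallskip

To obtain the list, apply Lemma~\ref{lem:gap} in $m$ well separated discs. By Lemma~\ref{lem:holder}, (G2) fails with probability at most $(3/4)^{m/p}$.

Each pair forms a cross, whose four arms belong alternately to $R$ and to $\tilde R$. Join the two arms of $R$ to the two feet, and the two arms of $\tilde R$ to the two bands, by four disjoint corridors. A corridor is a finite chain of rectangles in which consecutive ones cross each other. Let $\mathsf P$ be the union of the first two corridors. Let $\mathsf N$ be the union of the other two and of the bands. We arrange that
\begin{itemize}
\item $\mathsf P$ lies in the \emph{middle zone} $(0.4,0.6)\times(0,1)$ and avoids $\tilde R\cup\mathsf N$;
\item $\mathsf N$ lies in $[0.2,0.8]\times(0,1)$ and avoids $R$ and the feet;
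\item both are at distance at least $\rho/4$ from $\partial\Sigma$.
\end{itemize}
Crossings of the feet, of $R$ and of the rectangles of $\mathsf P$ glue to a vertical crossing of $B_0=[0.1,0.9]\times[r,1-r]$. Crossings of $\tilde R^*$ and of the rectangles of $\mathsf N$ glue to a connected set which crosses both bands.

\smallskip
(G3) For every listed pair, $|S(\tilde R)|\le M_1$, the rectangles of $\mathsf N$ have $S$-closed crossings at level $M_1$, and those of $\mathsf P$ have $T$-open crossings at level $-M_1-K$.
\smallskip

This fixes $M_1$, by Lemma~\ref{lem:S}(a) and $\mathsf C(K)$. For each pair choose three cutoffs in $C_c^\infty((0.1,0.9)\times(0,1))$ with values in $[0,1]$. The first, $\chi_0$, equals $1$ on $R\cup\tilde R$ and is supported in the middle zone away from the feet. The other two, $\chi_{\mathsf P}$ and $\chi_{\mathsf N}$, equal $1$ on $\mathsf P$ and on $\mathsf N$ respectively, and their supports obey the first two restrictions above. Consider the finitely many functions
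\begin{equation}\label{eq:shift}
f=c\chi_0+(2M_1+K_1)(\chi_{\mathsf P}-\chi_{\mathsf N}),\qquad c\in\tfrac{K_1}2\Z,\quad|c|\le M_1+K_1.
\end{equation}

\smallskip
(G4) All these functions satisfy $|(h,f)_\nabla|\le M_2$.
\smallskip

Let $\mathcal G\subset\{0,\ldots,n-1\}$ index the good blocks. Lemma~\ref{lem:holder} and a union bound give
\begin{equation}\label{eq:good}
\prob(|\mathcal G|<n/2)\le2^n\eps_1^{n/(2p)}\le\e^{-2\pi n}.
\end{equation}

\emph{Step 2: the shift.} Let $B_k=B_0+k$. For $J\subset\{0,\ldots,n-1\}$ put
\[
\mathcal F_J=\{S(R')<0\}\cap\big\{\{k:T(B_k)\ge-K\}=J\big\}.
\]
These events are disjoint. Suppose that $\mathcal A$ holds and $J\subset\mathcal G$. In each block of $J$, take a pair satisfying~\eqref{eq:gap}, and the function~\eqref{eq:shift} for which $S(\tilde R)+c\in[-K_1/2,0)$. Let $f_J$ be the sum of these functions. We claim that $\mathcal F_J$ holds after shifting by $f_J$.

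If $k\notin J$, then $T(B_k)\le T(R_{n,r})<-K$, and the shift does not change $T(B_k)$. Let $k\in J$. Since $f_J\ge c$ on $R$, after the shift we have $T(R)\ge-K_1\ge-K$. Also $f_J\ge M_1$ on $\mathsf P$ and $f_J\ge0$ on the feet. Gluing gives $T(B_k)\ge-K$.

It remains to check that $S(R')<0$ survives. In each block of $J$, remove from $R'$ the middle zone and the four notches $\{|w-z|_\infty<\rho\}$ at the ends of the bands. This leaves $|J|+1$ pieces. Before the shift, the $S$-closed horizontal crossing of $R'$ avoids the notches, by (G1). So each piece has an $S$-closed horizontal crossing. These crossings survive, because $f_J\le0$ on the pieces. Moreover $f_J\le-M_1$ on $\mathsf N$ and $f_J\le c$ on $\tilde R$. Hence, after the shift, $\tilde R^*$ and the rectangles of $\mathsf N$ have $S$-closed crossings. The ends of each band lie in the notches, so its crossing meets that of its piece. Together these crossings give $S(R')<0$, and the claim follows.

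\emph{Step 3: counting.} There are at most $C^{|J|}$ possible functions $f_J$. For each of them, the law of $h+f_J$ has density $\exp((h,f_J)_\nabla-\frac12\|f_J\|_\nabla^2)$. By (G4), this density is at most $C^{|J|}$ at the shifted fields of Step 2. So (L2) yields
\[
\prob(\mathcal A,\ J\subset\mathcal G)\le C_1^{|J|}\,\prob(\mathcal F_J),
\]
with $C_1$ depending only on $K_1$. Multiply by $C_1^{-|J|}$ and sum over $J$. By Lemma~\ref{lem:S}(c),
\[
\E\big[\mathbf 1_{\mathcal A}(1+C_1^{-1})^{|\mathcal G|}\big]\le\prob(S(R')<0)\le C\e^{-2(b+\lambda)^2n}.
\]
Together with~\eqref{eq:good}, this proves~\eqref{eq:arm} with $\delta=\frac12\log(1+C_1^{-1})$.

\emph{Step 4: the union bound.} Since $2(2\lambda)^2=\pi$, we can choose $\eps\in(0,\lambda)$ and $\beta\in(1,2)$ with $2(2\lambda-\eps)^2+\delta\ge\pi\beta$. Take $b=\lambda-\eps$ in~\eqref{eq:arm} and add $\eps$ to the field. For boundary value $\lambda$ we obtain
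\[
\prob\big(T(R_{n,r'})<-K+\eps\big)\le C\e^{-\pi\beta n}\qquad\text{for all }n,\ r'\text{ and all pull-backs}.
\]
Now work in $\HH$. A vertical crossing of $[x_1,x_2]\times[r,\rho]$ starts within $2r$ of one of $O(1/r)$ points $x\in r\Z$. It contains the image, under $w\mapsto x+2r\e^{\pi w}$, of a horizontal crossing of $R_{n,r'}$, where $n=\lfloor\pi^{-1}\log(\rho/2r)\rfloor$ and $r'$ is small. So a closed vertical crossing at level $-K+\eps$ has probability $O(r^{\beta-1})$. This is $\mathsf W(K-\eps)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
\begin{proposition}\label{prop:final}
A local model satisfying \textup{(R)} and \textup{(D)} satisfies $\mathsf C(0)$. If it is symmetric, then every pull-back to $\HH$, over the GFF with boundary value $\lambda$, has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\prob(T([x_1,x_2]\times[r,\rho])>0)\to1$ as $r\to0$, for all $x_1<x_2$ and $\rho>0$.
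\item For $r<\delta<1$, the two circular sides of $\{\delta\le|w|\le1,\ \operatorname{Im}w\ge r\}$ are joined by a closed crossing with probability at most $C\delta$, where $C$ is universal.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $K_1>0$. Start from Lemma~\ref{lem:start}, and apply Proposition~\ref{prop:improve} and Lemma~\ref{lem:WC} alternately. After finitely many steps we reach $\mathsf W(K_1)$ and $\mathsf C(K_1)$. Letting $K_1\to0$ gives $\mathsf C(0)$. Claim (b) follows from $\mathsf C(0)$ and Lemma~\ref{lem:S}(c) with $b=\lambda$, through the map $w\mapsto\delta\e^{\pi w}$.

By a conformal map it suffices to prove (a) for the bottom side of $\Sigma$. Suppose that, with positive probability, $[x_1,x_2]\times[r,\rho]$ has a closed vertical crossing for every $r$. By (L2) this remains true after subtracting $2\lambda\operatorname{Im}w$, that is, when the top side has boundary value $-\lambda$.

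By symmetry and $\mathsf C(0)$, we have $T(R')\le S^*(R)$ whenever $R'\succ R$. So $T<\infty$ on rectangles. Also, by Lemma~\ref{lem:S}(b) for $-h$, there is a.s.\ some $\rho'>0$ such that $[x_1,x_2]\times[1-\rho',1-r]$ has a $T$-closed vertical crossing for every $r$. Fix a value of $\rho'$ for which both events occur together with positive probability. Lower the field by a large constant on $[x_1,x_2]\times[\rho/2,1-\rho'/2]$. Then, with positive probability, $[x_1,x_2]\times[r,1-r]$ has a closed vertical crossing for every $r$.

However, $\eta$ runs from $-\infty$ to $\infty$ without touching $\partial\Sigma$. By Lemma~\ref{lem:WC} it is open at level $-K_1$ for every $K_1>0$. So one of these rectangles has horizontal threshold at least $0$, a contradiction.
\end{proof}

Now let $\Omega$ be a Jordan domain with boundary values $\pm\lambda$, and let $O_\pm$ be the two sides of $\eta$. Condition on $\eta$ as in Lemma~\ref{lem:WC}, and apply Proposition~\ref{prop:final}(a) in the Jordan domain $O_+$. We find that a.s.
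\begin{equation}\label{eq:follow}
\begin{gathered}
\text{every proper closed subarc of $\partial O_+$ is followed, within any $\eps>0$,}\\
\text{by a rational quad $Q\subset O_+$ with $T(Q)>0$.}
\end{gathered}
\end{equation}
By symmetry the same holds in $O_-$ with $T(Q^*)<0$. Taking the subarc $\eta$ proves Theorem~\ref{thm:rigid}.\qed

\section{The lattice case}\label{sec:lattice}
\subsection{Setup}
Until Subsection~\ref{sec:proof}, $\vr$ has law $\prob^0_{\Lambda_N}$, which is invariant under $\vr\mapsto-\vr$. Assumption (U) and the inequality of \citet{BL} give, for Lipschitz functions $G$ and vector fields $F$,
\begin{equation}\label{eq:BL}
\var\,G(\nabla\vr)\le C\,\E\|DG(\nabla\vr)\|_2^2,\qquad\E\,\e^{\langle F,\nabla\vr\rangle}\le\e^{C\|F\|_2^2}.
\end{equation}
A \emph{zoom} is a sequence $(N_j,z_j,r_j)$ with $r_j\to\infty$, together with a domain $\Omega$ and the rescaled fields $\Phi_j(w)=\vr(z_j+r_jw)$. We use three kinds.
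\begin{itemize}
\item \emph{Global:} $z_j=0$, $r_j=N_j$ and $\Omega=D$.
\item \emph{Boundary:} $z_j\in N_j\partial D$, $z_j/N_j$ converges, $r_j/N_j\to0$, and $\Omega$ is the limiting half-plane.
\item \emph{Bulk:} $B(z_j,10r_j)\subset N_jD$ and $\Omega=B(0,5)$. Here we subtract from $\Phi_j$ the average $\bar\vr$ of $\vr$ over the sites with $7r_j\le|x-z_j|\le8r_j$.
\end{itemize}
By~\eqref{eq:BL}, $\Phi_j$ is tight in $H^{-1}_{\rm loc}(\Omega)$. The next two propositions are proved in Section~\ref{sec:est}.

\begin{proposition}[Linear response]\label{prop:response}
There is a symmetric positive definite $\bar a=\bar a(U)$ such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Take a zoom and $f\in C_c^\infty(\Omega)$, and put $f_j=f((\cdot-z_j)/r_j)$. The law of $\vr$ and its tilt by $\exp\langle\bar a\nabla f_j,\nabla\vr\rangle$ can be coupled so that the rescaled fields satisfy $\Phi_j'-\Phi_j\to f$ locally uniformly, in probability.
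\item The field with the two-arc boundary condition of height $b$ can be coupled with $\vr$ so that their rescaled difference converges in probability to $\hh$, uniformly on compact subsets of $\overline D\setminus\{\sx,\sy\}$. Here $\hh$ is the bounded solution of $\nabla\cdot\bar a\nabla\hh=0$ with boundary values $\pm b$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Decoupling]\label{prop:decouple}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $r\ge1$, and let $z_1,\ldots,z_m\in N\partial D$ be at mutual distances at least $20r$. If $G_i$ is a bounded function of the heights in $B(z_i,3r)$, then $\var\sum_iG_i\le C_0\sum_i\var\,G_i$.
\item Take a zoom, disjoint compact sets $Z,Z'\subset\Omega$, and an open set $O$ with $Z\subset O\subset\Omega$. Consider the squares $P$ of the grid of mesh $1/m$ whose threefold enlargement lies in $O\cap B(0,m)$. Let $Y_P$ be the average of $\Phi_j$ over the sites in $P$, plus an independent standard Gaussian. If $G$ and $G'$ are functions of $\Phi_j|_Z$ and $\Phi_j|_{Z'}$ bounded by $1$, then $|\cov(G,G'\mid Y)|\le C/m$, for $m$ large and then $j$ large.
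\end{enumerate}
\end{proposition}

In the rest of this section we take $\bar a=I$, so that $\lambda_U=\lambda$. In general one applies $\bar a^{-1/2}$ to the plane and multiplies the heights by $(\det\bar a)^{1/4}$. This only changes constants below, since no rotational symmetry of the lattice is used.

\subsection{Scaling limits are local models}
By a \emph{limit} we mean a limit in law along a free ultrafilter.

\begin{lemma}\label{lem:local}
Take a zoom and numbers $q_j\ge0$. Every limit $(h,T)$ of $(\Phi_j,T_{\Phi_j}+q_j)$ is a local model satisfying \textup{(D)}, and it is symmetric if $q_j=0$. For global and boundary zooms, $h$ is the zero boundary GFF on $\Omega$.
\end{lemma}
\begin{proof}
Property (L1) is clear. The densities in Proposition~\ref{prop:response}(a) are uniformly integrable by~\eqref{eq:BL}. Hence the law of $h+f$ is the tilt of the law of $h$ by $\e^{(h,f)_\nabla}$. Since $h$ is centered, this gives $\frac{\De}{\De t}\log\E\,\e^{t(h,f)_\nabla}=t\|f\|_\nabla^2$. So the variables $(h,f)_\nabla$ define a zero boundary GFF $h^0$, and $h-h^0$ is harmonic. The law of $h-h^0$ is unchanged by all these tilts, so it is independent of $h^0$. Thus $h$ is a free field.

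For global and boundary zooms, \eqref{eq:BL} bounds the covariance of $h$, and hence that of $h-h^0$, by a multiple of the Green's operator of $\Omega$. The functions $\Delta f$ are dense for the corresponding norm, and $h-h^0$ annihilates them. So $h=h^0$.

A tilt by a function of $h$ does not change the conditional law of $T$. The coupling in Proposition~\ref{prop:response}(a) therefore gives (L2).

For (L3), let $G$ be a bounded continuous function of finitely many thresholds in $Z$. Let $G'$ be a bounded continuous function of finitely many thresholds and averages of the field in $Z'$. The likelihood of $Y$ is a bounded continuous function of finitely many averages. By Bayes' formula, the bound in Proposition~\ref{prop:decouple}(b) therefore passes to the limit $j\to\infty$. As $m\to\infty$, every smooth average of $h|_O$ is an $L^2$ limit of linear combinations of the $Y_P$. Since the noise is independent of $(h,T)$, conditional expectations given $Y$ converge in $L^2$ to those given $h|_O$. Hence $\cov(G,G'\mid h|_O)=0$, which gives (L3).

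Finally, by the symmetry $\vr\mapsto-\vr$, the dual model $T^*$ is the limit of $T_{\Phi_j}-q_j$. This proves the remaining claims.
\end{proof}

\begin{lemma}\label{lem:R}
For every zoom, every limit of $(\Phi_j,T_{\Phi_j})$ satisfies \textup{(R)}.
\end{lemma}
\begin{proof}
Let $q(j)$ be the least $q\ge0$ such that
\[
\prob\big(T_\vr^\circ(z,s)<\vr_s(z)-q\big)\le\eps_0\quad\text{for all $N$, $z$ and $s\in[1,j]$ with }B(z,10s)\subset ND,
\]
where $\vr_s(z)$ is defined like $h_s(z)$. It is finite by~\eqref{eq:BL}, and non-decreasing in $j$. If it is bounded, then (R) holds with $M=\sup_jq(j)$.

Suppose that $q(j)\to\infty$. For large $j$ there are $(N_j,z_j,r_j)$ with $r_j\le j$ for which the inequality fails with $q=q(j)-1$. Then $q(r_j)>q(j)-1$, so $r_j\to\infty$ and we have a bulk zoom. Let $T$ be a limit of $T_{\Phi_j}+q(j)$. By construction,
\begin{equation}\label{eq:record}
\prob\big(T^\circ(0,1)\le h_1(0)+1\big)\ge\eps_0.
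\end{equation}
Fix $c>0$. By Lemma~\ref{lem:local}, $T-c$ is a local model satisfying (D). It satisfies (R) with $M=c$, because $q(j)$ controls all scales below $r_j$. Pull it back by a conformal bijection $\Sigma\to\Omega$. Proposition~\ref{prop:final} gives $T(R)-c\ge S(R')$ for $R'\succ R$. As $c$ is arbitrary, $T=+\infty$ on all rectangles in $\Sigma$. Gluing gives $T^\circ(0,1)=+\infty$, which contradicts~\eqref{eq:record}.
\end{proof}

Thus Proposition~\ref{prop:final} applies to all these limits.

\subsection{Connections to the boundary}
Paths of sites are taken in the triangulated lattice. For an arc $J\subset\partial D$, let $J_\rho$ be the set of points within $\rho$ of $\partial D$ whose nearest boundary point lies in $J$. Given a level $\ell<0$, call a site \emph{open} if $\vr_x>\ell$. In particular all sites outside $\Lambda_N$ are open. A site of $\Lambda_N$ is \emph{deep} if its distance to $N\partial D$ is at least $\rho N/2$. A \emph{spike} is an open path in $NJ_\rho$ from a deep site to a site outside $\Lambda_N$.

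\begin{lemma}\label{lem:spike}
There is $\ell\in(-\lambda,0)$ such that, for every arc $J$,
\[
\lim_{\rho\to0}\liminf_{N\to\infty}\prob(\text{there is a spike})=1.
\]
\end{lemma}
\begin{proof}
Let $d\ge1$ and $M$ be parameters. Call a site \emph{tame} if it is within distance $d$ of $N\partial D$ and $|\vr|\le M$ within distance $4d$ of it. Call it \emph{blocking} if it is neither open nor tame. For $z\in N\partial D$, let $E(z,r)$ be the event that a blocking path joins $B(z,\delta r)$ to the complement of $B(z,r)$. Put $\pi_N(r)=\sup_z\prob(E(z,r))$.

If $r\ge4d$, then $E(z,r)$ depends only on the heights in $B(z,3r)$. Proposition~\ref{prop:decouple}(a) and Chebyshev's inequality give the following.
\begin{equation}\label{eq:cheb}
\begin{minipage}{0.85\textwidth}
Let $r\ge4d$ and $\pi_N(r)\le\frac12$. Given $m\ge2$ boundary points at mutual distances at least $20r$, the probability that some blocking path passes within $\delta r$ of all of them is at most $C_0/m$.
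\end{minipage}
\end{equation}
Choose $L\ge100$ with $2C_0/\lfloor L/50\rfloor\le\frac18$. Then choose $\delta\le1/(4L)$ so small that the bound in Proposition~\ref{prop:final}(b), with $4\delta$ in place of $\delta$, is at most $\frac18$.

\emph{Step 1: one change of scale.} We claim that there are $\ell\in(-\lambda,0)$, $r_0$ and $c_0>0$, not depending on $d$ or $M$, such that
\begin{equation}\label{eq:rec}
\max(r_0,4Ld)\le r\le c_0N\ \text{ and }\ \pi_N(r/L)\le\tfrac12\quad\Longrightarrow\quad\pi_N(r)\le\tfrac12.
\end{equation}
Otherwise there is a boundary zoom of counterexamples, with levels $\ell_j\downarrow-\lambda$ and $\prob(E(z_j,r_j))>\frac12$. Take a limit of it. Level $-\lambda$ with boundary value $0$ is equivalent to level $0$ with boundary value $\lambda$, so Proposition~\ref{prop:final} applies. Let $\theta=\delta/(2L)$ and $0<\theta'<\theta/4$. A path realizing $E(z_j,r_j)$, stopped when it leaves the ball, is of one of three types.
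\begin{itemize}
\item It stays at distance at least $\theta'r_j$ from the boundary. By Proposition~\ref{prop:final}(b), the limiting probability of this is at most $\frac18$.
\item It has points at distances below $\theta'r_j$ and above $\theta r_j$ from the boundary. After rescaling and rotation it then crosses $[-2,2]\times[2\theta',\theta/2]$ vertically. By Proposition~\ref{prop:final}(a), the limiting probability is at most $\frac18$ if $\theta'$ is small.
\item It stays within $\theta r_j$ of the boundary. Then, on one side of $z_j$, it passes within $\delta r_j/L$ of all boundary points whose distance to $z_j$ is between $r_j/4$ and $3r_j/4$. By~\eqref{eq:cheb} at scale $r_j/L$, this has probability at most $\frac18$.
\end{itemize}
The sum is less than $\frac12$, a contradiction. This proves~\eqref{eq:rec}.

Fix $d\ge r_0$, large compared with the range of $H$. By~\eqref{eq:BL} we can choose $M$ so that, for all $N$ and $z\in N\partial D$, all sites of $B(z,d)$ are tame with probability at least $\frac12$. Since $4L\delta\le1$, this gives $\pi_N(r)\le\frac12$ for $r\in[4d,4Ld]$. By~\eqref{eq:rec}, the same holds for all $r\in[4d,c_0N]$.

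\emph{Step 2: from tame sites to spikes.} Take $n$ disjoint closed subarcs $J^1,\ldots,J^n$ in the interior of $J$. By planar duality, either $NJ^i_\rho$ contains a non-blocking path from a deep site to the outside of $\Lambda_N$, or a blocking path passes within $2\rho N$ of every point of $NJ^i$. Apply~\eqref{eq:cheb} with $r=2\rho N/\delta$. For small $\rho$ and large $N$, the first alternative holds for all $i$ with probability at least $1-1/n$.

Let $\mathcal A_v$ be the event that there is no spike, that $v$ is tame, and that an open path in $NJ_\rho$ joins a deep site to a neighbour of $v$. If there is no spike, the first non-open site $v$ on each of the $n$ paths satisfies $\mathcal A_v$. Hence
\[
n\big(\prob(\text{no spike})-1/n\big)\le\sum_v\prob(\mathcal A_v),
\]
where $v$ runs over the sites of $\bigcup_iNJ^i_\rho$ within $d$ of the boundary.

Let $B_v$ be the lattice square of side $4d$ centered at $v$. It contains sites outside $\Lambda_N$. On $\mathcal A_v$, add $M$ to the heights in $B_v\cap\Lambda_N$. Since $v$ is tame, this changes $H$ by a bounded amount. The new configuration lies in the event $\mathcal A_v'$ that $B_v$ is entirely open, that there is a spike, and that every spike meets $B_v$. So $\prob(\mathcal A_v)\le C\prob(\mathcal A_v')$.

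If $B_v$ and $B_{v'}$ are disjoint, then $\mathcal A_v'$ and $\mathcal A'_{v'}$ are incompatible. Indeed, we could follow a spike from its deep end until it first meets one of the two squares, and finish it inside that square, thus avoiding the other. Therefore $\sum_v\prob(\mathcal A_v')\le Cd^2$, and $\prob(\text{no spike})\le C/n$ with $C$ independent of $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Let $\vr^N$ now have the two-arc boundary condition of height $\lambda$, coupled with the zero boundary field as in Proposition~\ref{prop:response}(b). Let $(h,T,\gamma)$ be any limit of $(\vr^N,T_{\vr^N},\gamma_N)$. By Lemma~\ref{lem:local}, $h$ is the GFF with boundary values $\pm\lambda$. It suffices to prove $\gamma\subset\eta$, because $\gamma$ is connected and contains both endpoints of the simple arc $\eta$. After passing to a subsequence, we may assume that the field, the curve and the thresholds of rational quads converge a.s.

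On any compact subset of $D$, the function $\hh$ agrees with some $f\in C_c^\infty(D)$. By Proposition~\ref{prop:response}(a), adding $f$ to the zero boundary field has the same limit as tilting it. Hence $T$ is the local model given by the global zoom, taken over $h$. It is symmetric and satisfies (R), so~\eqref{eq:follow} holds.

Fix $\eps>0$. Choose closed arcs $J$ and $J'$ in the interior of $\partial_+$, within arc length $\eps$ of $\sx$ and $\sy$ respectively. By Lemma~\ref{lem:spike}, for small $\rho$ and large $N$, the zero boundary field has spikes at both with probability at least $1-\eps$. Near these arcs $\hh$ is close to $\lambda$, and $\ell+\lambda>0$. So, for small $\rho$, we have $\vr^N>0$ on both spikes with probability at least $1-2\eps$.

Apply~\eqref{eq:follow} to the subarc of $\partial O_+$ made of $\eta$ and the two pieces of $\partial_+$ of length $2\eps$ next to $\sx$ and $\sy$. For large $N$ we obtain a path on which $\vr^N>0$ and which follows this subarc as closely as we wish. It passes along $J$ and $J'$ at depth less than $\rho/4$, so it meets both spikes.

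Thus, with probability at least $1-3\eps$, there is a path within $C\eps$ of $\eta$ on which $\vr^N>0$, and which joins the positive boundary sites near $\sx$ to those near $\sy$. Extend it outwards through the positive boundary sites. The curve $\gamma_N$ cannot meet it. Given $\eps'>0$, for $\eps$ small this path separates $\sx$ from all points of $\overline{O_+}$ at distance more than $\eps'$ from $\eta$. Indeed, since $O_+$ is a Jordan domain, these points can be joined to the middle of $\partial_+$ at a distance from $\eta$ that is bounded below. Letting $\eps\to0$ and then $\eps'\to0$ gives $\gamma\cap\overline{O_+}\subset\eta$ a.s. The same argument applies to $O_-$.\qed

\section{Estimates for the discrete field}\label{sec:est}
\subsection{Proof of Proposition~\ref{prop:decouple}}
We localize the representation of \citet{HS}. Let $\mu\propto\e^{-\mathcal H}$ on $\R^\Lambda$, with $\mathcal H''$ bounded and uniformly positive. For a vector field $v=(v_x(\vr))_{x\in\Lambda}$ put
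\[
\partial^*v=\sum_x(v_x\partial_x\mathcal H-\partial_xv_x),\qquad\mathcal E(v)=\E\sum_{x,y}(\partial_xv_y)^2+\E\langle v,\mathcal H''v\rangle.
\]
Integration by parts gives
\[
\E(\partial^*v)^2=\E\sum_{x,y}\partial_xv_y\,\partial_yv_x+\E\langle v,\mathcal H''v\rangle\le\mathcal E(v),
\]
with equality for gradients. By approximation it suffices to consider smooth Lipschitz observables. Given such a $G'$, solve $\partial^*\partial u=G'-\E G'$ and put $v=\partial u$. Then $\mathcal E(v)=\var\,G'$. Differentiating the equation gives $\mathcal E(v,\tilde v)=\E\langle\partial G',\tilde v\rangle$ for all $\tilde v$. If $G$ depends only on sites where a deterministic function $\chi$ equals $1$, then
\begin{equation}\label{eq:loc}
|\cov(G,G')|=|\E\langle\partial G,\chi v\rangle|=|\cov(G,\partial^*(\chi v))|\le\big(\var\,G\cdot\mathcal E(\chi v)\big)^{1/2}.
\end{equation}

(a) Take $\mathcal H=H$ and $G'=\sum G_i$. Let $\chi_i$ equal $1$ on $B(z_i,3r)$ and vanish outside $B(z_i,6r)$, with $|\nabla\chi_i|\le C/r$. We extend $v$ by zero outside $\Lambda_N$, so it vanishes on a fixed fraction of each ball $B(z_i,8r)$. Poincar\'e's inequality and (U) give $\sum_i\mathcal E(\chi_iv)\le C\mathcal E(v)$. Summing~\eqref{eq:loc} over $i$ yields $\var\,G'\le C(\sum_i\var\,G_i)^{1/2}(\var\,G')^{1/2}$.

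(b) Write $r=r_j$. In the bulk case, first change coordinates by subtracting $\bar\vr$ from the heights in $B(z_j,6r)$. Since $H$ depends only on gradients, the rows of its Hessian indexed by the sites of $B(z_j,5r)$ are unchanged. In all cases the values of $\Phi_j$ in $\Omega$ are now coordinates.

Given $Y$, the Hamiltonian is $\mathcal H=H+\frac12\sum_P(\Phi_P-Y_P)^2$, where $\Phi_P$ is the average over $P$. Let $\chi$ be a rescaled smooth cutoff which equals $1$ near $Z$ and has compact support in $O\setminus Z'$. Then $\mathcal E(v,\chi^2v)=0$, so
\[
\mathcal E(\chi v)=-\frac12\E\sum_{x,y}\mathcal H''_{xy}(\chi_x-\chi_y)^2v_xv_y\le\frac C{r^2}\,\E\sum_P\sum_{x\in P}v_x^2.
\]
Here we used that $H$ has finite range. We also used that a square with $|P|\asymp(r/m)^2$ sites contributes entries $|P|^{-2}$, and that $\chi$ varies by at most $C/m$ on it. Poincar\'e's inequality in $P$ gives
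\[
\sum_{x\in P}v_x^2\le C(r/m)^2\Big(v_P^2+\sum_{x\in P}|\nabla v_x|^2\Big).
\]
Hence $\mathcal E(\chi v)\le Cm^{-2}\mathcal E(v)\le Cm^{-2}$, and~\eqref{eq:loc} concludes the proof.\qed

\subsection{A coupling of Gibbs measures}
We couple fields through a common noise, as in \citet{FS} and \citet{Miller11}, and homogenize the equation for their difference, as in \citet{NS} and \citet{AD}. To avoid the maximum principle, we run the dynamics in the space of gradients and use the perturbation argument of \citet{Meyers}; compare \citet{CS}.

For a vector field $\zeta:\Z^2\to\R^2$, let $A(\zeta)$ and $a(\zeta)$ be the gradient and the Hessian of $\sum_xU((\zeta_{x+y})_{y\in\mathcal N})$. The matrix $a(\zeta)$ has finite range. After rescaling the heights we may assume $c\le a\le1$ on $\ell^2$. Then $b=I-a$ has norm at most $1-c$.

Let $\Pi_N$ be the orthogonal projection onto the gradients of functions supported in $\Lambda_N$. Let $B$ be a family of independent two-sided Brownian motions indexed by the edges. The tilt of $\prob^\xi_{\Lambda_N}$ by $\e^{\langle F,\nabla\vr\rangle}$ is invariant for
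\[
\De\nabla\vr_t=-\Pi_N\big(A(\nabla\vr_t)-F\big)\De t+\sqrt2\,\Pi_N\De B_t,\qquad\vr_t=\xi\text{ outside }\Lambda_N.
\]
The flow is a strict contraction, so there is a unique stationary solution $\vr^{\xi,F}$ driven by $B$. Put $w=\vr^{\xi,F}-\vr^{0,0}$. Variation of constants gives
\begin{equation}\label{eq:w}
\nabla w_t=(I-\Pi_N)\nabla\xi+\Pi_NF+\int_{-\infty}^t\e^{s-t}\,\Pi_Nb^N_s\nabla w_s\,\De s,
\end{equation}
where $b_s^N=\int_0^1b(\nabla\vr_s^{0,0}+\tau\nabla w_s)\De\tau$. The difference of any two stationary solutions satisfies an equation of the same form.

Let $\omega(x)=1+\dist(x,\{N\sx,N\sy\})$ and $\|F\|_{q,\alpha}=\|\omega^\alpha F\|_{\ell^q}$.

\begin{lemma}\label{lem:meyers}
For $q\ge2$ close to $2$ and $\alpha\ge0$ close to $0$, a.s.\ and uniformly in $N$,
\[
\|\nabla w_t\|_{q,\alpha}\le C\big(\|\nabla\xi\|_{q,\alpha}+\|\Pi_NF\|_{q,\alpha}\big).
\]
The same bound holds for the difference of any two stationary solutions, in terms of the differences of their data.
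\end{lemma}
\begin{proof}
Let $\nabla u=\Pi_NF$ with $u$ supported in $\Lambda_N$. The Caccioppoli and Sobolev--Poincar\'e inequalities give, for every ball $\mathsf B$,
\[
\big(\operatorname{avg}_{\mathsf B}|\nabla u|^2\big)^{1/2}\le C\operatorname{avg}_{4\mathsf B}|\nabla u|+C\big(\operatorname{avg}_{4\mathsf B}|F|^2\big)^{1/2}.
\]
If all sites of $2\mathsf B$ are in $\Lambda_N$, one subtracts the mean of $u$ here. Otherwise $u$ vanishes on a fixed fraction of $4\mathsf B$, because $\partial D$ is smooth. Gehring's lemma \citep[Chapter V]{Giaquinta} then bounds $\Pi_N$ on $\ell^{q_0}$ for some $q_0>2$, uniformly in $N$.

Testing the equation for $u$ with $\omega^{2\alpha}u$ gives, for small $\alpha$,
\[
\|\nabla u\|_{2,\alpha}\le C\|F\|_{2,\alpha}+C\alpha\|u\|_{2,\alpha-1}.
\]
Poincar\'e's inequality on dyadic annuli around $N\sx$ and $N\sy$ gives $\|u\|_{2,\alpha-1}\le C\|\nabla u\|_{2,\alpha}$. So $\Pi_N$ is uniformly bounded for $\|\cdot\|_{2,\alpha_0}$, for some $\alpha_0>0$.

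The matrices $b$ are uniformly bounded for both norms, since they have finite range. By Riesz--Thorin and Stein--Weiss interpolation, the norm of $\Pi_Nb$ is at most $1-c/2$ when $(q,\alpha)$ is close to $(2,0)$. The claim follows by iterating~\eqref{eq:w}.
\end{proof}

\subsection{The homogenized matrix}
On square integrable vector fields that are stationary under $\Z^2$, use the norm $(\E|X(0)|^2)^{1/2}$. Let $\Pi$ be the orthogonal projection onto the closure of the gradients of stationary scalar fields. The contraction principle gives unique bounded solutions of
\begin{align}
\zeta_t&=\int_{-\infty}^t\e^{s-t}\,\Pi\big(\sqrt2\,\De B_s+(\zeta_s-A(\zeta_s))\De s\big),\label{eq:zeta}\\
\Xi_t^e&=e+\int_{-\infty}^t\e^{s-t}\,\Pi\big(b(\zeta_s)\Xi_s^e\big)\De s,\qquad e\in\R^2.\label{eq:Xi}
\end{align}
They are functions of $B$, stationary in space and time, and ergodic in space. Also $\E\,\Xi^e=e$. Define
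\begin{equation}\label{eq:abar}
\hat ae=\E\big[(a(\zeta_0)\Xi_0^e)(0)\big],\qquad\bar a=\tfrac12(\hat a+\hat a^{\mathsf T}).
\end{equation}
We have $\partial_t\Xi^e=-\Pi(a\Xi^e)$, and $\E|\Xi^e-e|^2$ is constant in time. Hence $e\cdot\bar ae=\E[\Xi^e\cdot a\Xi^e]\ge c|e|^2$. For~\eqref{eq:gauss} the matrix $a$ is deterministic and $\Xi^e=e$. Only the term $i=1$ acts on constant vector fields, so $\bar a=\kappa_1I/4$.

\begin{lemma}\label{lem:loclimit}
Let $\mathsf B_j\subset\Lambda_{N_j}$ be boxes whose sides, and whose distances to $\Lambda_{N_j}^c$, tend to infinity. If $x$ is uniform in $\mathsf B_j$, then $\nabla\vr^{0,0}_t(x)-\zeta_t(x)\to0$ in probability.
\end{lemma}
\begin{proof}
The process $\nabla\vr=\nabla\vr^{0,0}$ solves~\eqref{eq:zeta} with $\Pi_N$ in place of $\Pi$. The field $X_s=\nabla\vr_s-A(\nabla\vr_s)$ is centered, since $U$ is even. By~\eqref{eq:BL} its covariance is at most $C$ times the identity. So the pair $(\nabla\vr,B)$ seen from $x$ is tight, and every limit is stationary in space.

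The rows of $\Pi_N$ seen from $x$ converge in $\ell^2$ to those of the projection onto gradients in $\ell^2(\Z^2;\R^2)$. On centered stationary fields with bounded covariance operator, convolution with these rows is $\Pi$. By the covariance bound, every limit therefore solves~\eqref{eq:zeta}. By contraction it equals $(\zeta,B)$. Since $\zeta$ is a function of $B$, and the law of $B$ seen from $x$ does not depend on $j$, the convergence holds in probability.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:response}}
Take a zoom and drop the index $j$. Let $g\in C_c^\infty(\Omega)$ and $g_r=r^{-1}g((\cdot-z)/r)$. For a stationary square integrable vector field $X$ that is a function of $B$, we claim that
\begin{equation}\label{eq:twoscale}
\E\big\|\Pi_N(g_rX)-\mathbf 1_{\Lambda_N}g_r\,\Pi X-\Pi_N(g_r\E X)\big\|_2^2\to0.
\end{equation}
By ergodicity and the spectral theorem, $X$ is a limit of sums of a constant, a gradient $\nabla u$ and a curl $(\nabla_2^*u',-\nabla_1^*u')$, with $u,u'$ stationary. For constants the claim is trivial. In the other two cases, $g_rX$ differs by $O(1/r)$ in this norm from the gradient of $g_ru$ or the curl of $g_ru'$. The projection $\Pi_N$ fixes the former and annihilates the latter, which proves~\eqref{eq:twoscale}. For a global zoom, \eqref{eq:twoscale} extends to all $g\in C_c^\infty(\R^2)$, by approximating $g\mathbf 1_D$ in $L^2$.

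(a) Let $f\in C_c^\infty(\Omega)$. For a global zoom we allow any $f\in C_c^\infty(\R^2)$. Put $f_r=f((\cdot-z)/r)$, and take $\xi=f_r$ and $F=\bar a\nabla f_r$ in~\eqref{eq:w}. Define
\[
\Theta_t=\nabla f_r+\mathbf 1_{\Lambda_N}\sum_{i=1}^2\nabla_if_r\,(\Xi_t^{e_i}-e_i).
\]
By~\eqref{eq:twoscale}, \eqref{eq:Xi} and~\eqref{eq:abar},
\[
\int_{-\infty}^t\e^{s-t}\,\Pi_Nb(\zeta_s)\Theta_s\,\De s=\Theta_t-\nabla f_r+\Pi_N\big((I-\hat a)\nabla f_r\big)+o(1)
\]
in $L^2(\prob;\ell^2)$. We may replace $\hat a$ by $\bar a$, because $(\hat a-\bar a)\nabla f_r$ is within $O(1/r)$ of a curl. So $\Theta$ solves~\eqref{eq:w} up to $o(1)$, with $b(\zeta_s)$ in place of $b_s^N$.

Lemma~\ref{lem:meyers} gives $\|\nabla w\|_2\le C$, so $\nabla w\to0$ at most sites of the support of $f_r$. By Lemma~\ref{lem:loclimit} and the continuity of $D^2U$, the bounded entries of $b_s^N-b(\zeta_s)$ tend to zero in probability, on average over the part of this support in $\Lambda_N$. The variables $r^2|\Theta_s(x)|^2$ are uniformly integrable. Hence $\Pi_N(b_s^N-b(\zeta_s))\Theta_s\to0$ in $L^2(\prob;\ell^2)$. Subtracting the two equations, and using stationarity in time, we obtain
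\[
\big(\E\|\nabla w_0-\Theta_0\|_2^2\big)^{1/2}\le(1-c)\big(\E\|\nabla w_0-\Theta_0\|_2^2\big)^{1/2}+o(1).
\]
By the ergodic theorem, the rescaled gradient of $w_0$ therefore converges weakly to $\nabla f$, in probability. By Lemma~\ref{lem:meyers} with $\alpha=0$, it is bounded in $L^q(\R^2)$ for some $q>2$. Morrey's inequality gives equicontinuity. So the rescaled $w_0$ converges locally uniformly to $f$, up to an additive constant. The constant is fixed by the boundary condition, or by subtracting $\bar\vr$ in the bulk case. This proves (a).

(b) First let the boundary condition be $\xi(\cdot/N)$ with $\xi\in C_c^\infty(\R^2)$, and let $F=0$. Let $u$ solve $\nabla\cdot\bar a\nabla u=0$ in $D$ with boundary values $\xi$. Choose $f$ with $f-\xi\in C_c^\infty(D)$ and $\|\nabla(f-u)\|_{L^2(D)}\le\eps$. The interpolation of a function supported in $\Lambda_N$ belongs to $H_0^1(D)$, so
\[
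\limsup_{N\to\infty}\|\Pi_N(\bar a\nabla f_N)\|_2\le C\eps.
\]
By Lemma~\ref{lem:meyers}, $\nabla w_0$ is eventually within $C\eps$ in $\ell^2$ of the gradient treated in (a). Letting $\eps\to0$ and using equicontinuity, we find that the rescaled $w_0$ converges uniformly to $u$, in probability.

Only the values of the two-arc boundary condition near $\Lambda_N$ matter. They have an extension $\xi_N$, supported in a ball of radius $CN$, with $|\nabla\xi_N|\le C/\omega$. We can choose it so that, outside the $\eps N$-neighbourhoods of $N\sx$ and $N\sy$, it agrees with $\xi^\eps(\cdot/N)$, where $\xi^\eps$ is smooth, $|\xi^\eps|\le b$ and $|\nabla\xi^\eps|\le C/\eps$. Choose $\alpha>0$ and $q>2$ as in Lemma~\ref{lem:meyers}, with $\beta=\alpha-1+2/q>0$. Then
\[
N^{-\beta}\big\|\nabla\big(\xi_N-\xi^\eps(\cdot/N)\big)\big\|_{q,\alpha}\le C\eps^\beta.
\]
By Lemma~\ref{lem:meyers} and Morrey's inequality, the fields with these two boundary conditions differ by $O(\eps^\beta)$ on each compact subset of $\overline D\setminus\{\sx,\sy\}$. On such a set, the solutions with boundary values $\xi^\eps$ converge uniformly to $\hh$ as $\eps\to0$. This proves (b).\qed

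\end{document}
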